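\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathcal B}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\ord}{ord}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Linear independence among $1,\zeta(3),\zeta(5),\zeta(7)$]{Three of the numbers $1$, $\zeta(3)$, $\zeta(5)$, $\zeta(7)$ are linearly independent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ball and Rivoal proved that $1,\zeta(3),\zeta(k)$ are linearly independent over $\Q$ for some odd $k\le 169$. Work of Zudilin, Fischler--Zudilin and Lai lowered this bound to $75$. We show that one can take $k=5$ or $k=7$. The proof uses a two-block version of the Hankel determinant in Fauzan's work on $\zeta(5)$.
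\end{abstract}
\maketitle

\section{Introduction}

\subsection{Context and main result}
The numbers $1,\zeta(3),\zeta(5),\zeta(7),\ldots$ are expected to be linearly independent over $\Q$. Ap\'ery \cite{Ap} proved this for the first two. Ball and Rivoal \cite{BR} proved that the whole sequence spans a space of infinite dimension, and Fischler \cite{Fi} strengthened their quantitative bound.

The first question beyond Ap\'ery's theorem is how far one must go to find a third independent number. Let $\kappa$ be the least odd integer such that $1,\zeta(3),\zeta(\kappa)$ are linearly independent over $\Q$. Conjecturally $\kappa=5$. The successive bounds known to us are $\kappa\le169$ (Ball and Rivoal \cite{BR}), $\kappa\le145$ (Zudilin \cite{Zu1}), $\kappa\le139$ (Fischler and Zudilin \cite{FZ}) and $\kappa\le75$ (Lai \cite{La1}). We prove that $\kappa\le7$.

\begin{thm}\label{thm}
We have
\[
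\dim_\Q\bigl(\Q+\Q\,\zeta(3)+\Q\,\zeta(5)+\Q\,\zeta(7)\bigr)\ge3 .
\]
Equivalently, at least one of the triples $1,\zeta(3),\zeta(5)$ and $1,\zeta(3),\zeta(7)$ is linearly independent over $\Q$.
\end{thm}

In particular, at least one of $\zeta(5)/\zeta(3)$ and $\zeta(7)/\zeta(3)$ is irrational. The proof does not tell us which triple is independent, so the equality $\kappa=5$ is not established here.

\subsection{Idea of the construction}
If the theorem is false, Ap\'ery's theorem gives relations
\begin{equation}\label{hyp}
\zeta(s)-\beta_s\zeta(3)=\xi_s,\qquad \beta_s,\xi_s\in\Q,\qquad s=5,7 .
\end{equation}
Each relation yields a linear functional $L_s$, given by an integral over $y\in(0,\infty)$, which takes rational values on a large space of rational functions. We form a determinant $\Delta_n$ of size $34n$, with $18n$ columns coming from $L_5$ and $16n$ from $L_7$.

Putting both functionals in one determinant has two advantages. Analytically, both kernels decay like $e^{-2\pi y}$, so a real combination of them decays like $e^{-4\pi y}$. Column operations replace the kernel of the second block by this combination without changing the determinant. Arithmetically, the two blocks have the same poles. Each pole contributes a matrix of rank one, so its denominator is paid for once rather than once per block. We will show that $\Delta_n$ is a nonzero rational number which is too small for its denominator.

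\subsection{Related work}
Hankel determinants were proposed as a tool for irrationality proofs by Zudilin \cite{Zu2}, and Brown \cite{Br} developed a multivariable version. The closest predecessor of this paper is Fauzan's proof that $\zeta(5)$ is irrational \cite{Fa}; see \cite{FW} for a second proof. From \cite{Fa} we take the type of functional, with Bernoulli numbers as moments and zeta tails at the poles, and the shape of the rational weight. The plan of comparing an analysis by residue classes modulo $p$ with a logarithm potential estimate is also from there. Pad\'e approximation of zeta tails goes back to Pr\'evost \cite{Pr}.

Lai \cite{La2} built a hypothetical linear relation into a functional to prove the independence of $1,\zeta(3),\zeta(4)$. Fischler, Lai, Sprang and Zudilin \cite{FLSZ} used a difference equation to prove that Hankel determinants do not vanish. Our \S\ref{sec:nv} is a two-function argument of that kind, in the style of Shidlovskii's lemma. Block Hankel determinants and their energies are classical in Hermite--Pad\'e theory \cite{NS}, and the superposition of arcsine measures in \S\ref{sec:ub} follows Buyarov and Rakhmanov \cite{BuR}. Our proof does not depend on any theorem from the recent preprints just mentioned.

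\section{Construction of the determinants}\label{sec:con}
Put
\[
\B(f)=\frac\pi2\int_{-\infty}^{\infty}f(-\tfrac12+iy)\sech^2(\pi y)\dd y .
\]
This functional is invariant under $x\mapsto-1-x$. The classical integral formulas for the Bernoulli numbers and the Hurwitz zeta function read
\[
\B(x^m)=B_m,\qquad \B\bigl((x+a)^{-m}\bigr)=m\,\zeta(m+1,a)\quad(m\ge1,\ \Re a>\tfrac12).
\]
We use the variable $t=x(x+1)$. Let $F(t)$ be a rational function with no pole in $(-\infty,-\frac14]$. For $s\in\{3,5,7\}$ set
\[
F^*(x)=(2x+1)F(x^2+x),\qquad \Lambda_s(F)=-\frac{\B\bigl((F^*)^{(s-2)}\bigr)}{2(s-1)!}.
\]
For $F=1/(t-z^2-z)$ we have $F^*=1/(x-z)+1/(x+z+1)$. Since $s$ is odd, it follows that
\begin{equation}\label{cauchy}
\Lambda_s\Bigl(\frac1{t-z^2-z}\Bigr)=\zeta(s,z+1)\qquad(\Re z>-\tfrac12).
\end{equation}
Integration by parts gives $\Lambda_s(F)=\int_0^\infty F(-\frac14-y^2)\,w_s(y)\dd y$, where
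\begin{equation}\label{kernel}
w_s(y)=-\frac{\pi i^{s-1}y}{(s-1)!}\,\frac{\mathrm d^{s-2}}{\mathrm dy^{s-2}}\sech^2(\pi y)
=\frac{2(2\pi i)^{s-1}}{(s-1)!}\,ye^{-2\pi y}+O(ye^{-4\pi y}).
\end{equation}

From now on we assume \eqref{hyp}, and $n$ is a large integer. Implied constants may depend on $\beta_s$ and $\xi_s$, but not on $n$ or on a prime $p$. For $s=5,7$ put
\[
L_s=\Lambda_s-\beta_s\Lambda_3,\qquad g_s(z)=z^{-s}-\beta_sz^{-3},\qquad f_s(z)=\sum_{k\ge1}g_s(z+k).
\]
Write $t_j=j(j+1)$. By \eqref{cauchy} and \eqref{hyp}, for integers $j\ge0$ we have
\begin{equation}\label{nodes}
L_s\Bigl(\frac1{t-t_j}\Bigr)=f_s(j)=\xi_s-\sum_{k=1}^jg_s(k)\in\Q .
\end{equation}
Suppose that $F\in\Q(t)$ has only simple poles, all among the $t_j$. Its residue $\rho_j$ at $t_j$ is also the residue of $F^*$ at $j$ and at $-j-1$. If $P$ is the polynomial part of $F^*$, then
\begin{equation}\label{value}
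L_s(F)=\sum_j\rho_jf_s(j)-\frac{\B(P^{(s-2)})}{2(s-1)!}+\frac{\beta_s}4\B(P')\in\Q .
\end{equation}

Now define
\[
D_m(t)=\prod_{j=0}^{m-1}(t-t_j)=\prod_{k=-m}^{m-1}(x-k),\qquad
R_s=\frac{D_n^{\,s}}{D_{25n}},\qquad h_5=18,\quad h_7=16 .
\]
Note that $\deg(t^kR_s)<-2n$ for $k<h_sn$. For $q\in\Z[t]$, consider the square matrix
\begin{equation}\label{matrix}
M=\bigl(L_s(q\,t^{i+k}R_s)\bigr),
\end{equation}
with rows indexed by $0\le i<34n$ and columns indexed by the pairs $(s,k)$, where $s\in\{5,7\}$ and $0\le k<h_sn$. Set $\Delta_n=\det M\in\Q$. The polynomial $q$ is chosen in the next section.

The determinant does not change if we replace the powers of $t$ by monic polynomials of the same degrees. This can be done independently for the rows and for each block of columns.

\section{Nonvanishing of $\Delta_n$}\label{sec:nv}

\begin{prop}\label{nv}
There is a constant $C$ such that, for every large $n$, we have $\Delta_n\ne0$ for some monic $q$ of degree $C$ whose roots are integers in $[1,34n+C]$.
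\end{prop}

\begin{proof}
Let $N=34n+C$. We first show that, for a suitable $C$, the matrix $(L_s(t^{i+k}R_s))$ with $N$ rows has independent columns. Otherwise there are $F_s=P_sR_s$, not both zero, with $P_s\in\Q[t]$ and $\deg P_s<h_sn$, such that
\begin{equation}\label{orth}
L_5(t^iF_5)+L_7(t^iF_7)=0\qquad(0\le i<N).
\end{equation}
Put $a_s(z)=F_s(z^2+z)$ and
\[
\psi(z)=\sum_{s=5,7}L_s\Bigl(\frac{F_s(t)}{t-z^2-z}\Bigr).
\]
The function $\psi$ is holomorphic for $\Re z>-\frac12$. Expanding $1/(t-z^2-z)$ as a finite geometric series and using \eqref{orth}, we get $\psi(z)=O(z^{-2N})$ as $z\to+\infty$. Also $a_s(z)=O(z^{-4n})$. Partial fractions give
\[
\psi=a_0+a_5f_5+a_7f_7,
\]
where $a_0$ is a rational function of $z^2+z$ whose poles in $z$ are simple and lie in $\Z$.

Choose among $a_5,a_7$ a basis $b_1,\dots,b_d$ of their span over $\C$, so that $d\in\{1,2\}$. Then $\psi=a_0+\sum_kb_ke_k$, where each $e_k$ is a nontrivial constant combination of $f_5$ and $f_7$. Consider
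\[
\Omega(z)=\det\bigl(\psi(z+i),\,b_1(z+i),\dots,b_d(z+i)\bigr)_{0\le i\le d}.
\]
For each $k$, subtract $e_k(z)$ times the column of $b_k$ from the first column. Since
\begin{equation}\label{diff}
f_s(z+1)=f_s(z)-g_s(z+1),
\end{equation}
all entries become rational functions. Thus $\Omega$ is rational, and its poles are integers and have absolutely bounded order.

We claim that $\Omega\ne0$. The determinant $\det(b_k(z+i))_{0\le i<d,\,1\le k\le d}$ is nonzero, because a nonconstant rational function is not periodic. So if $\Omega=0$, there are rational functions $r_k$ with
\[
\psi(z+i)=\sum_k\bigl(e_k(z)+r_k(z)\bigr)b_k(z+i)\qquad(0\le i\le d).
\]
Comparing the last $d$ equations at $z$ with the first $d$ equations at $z+1$ shows that $e_k+r_k$ has period $1$. By \eqref{diff}, $r_k(z+1)-r_k(z)$ then has exactly one pole in $\C$. But a difference of this form has either no pole or at least two. This proves the claim.

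Since $g_s$ is odd, $f_s(-1-z)$ also satisfies \eqref{diff}. Hence replacing $\psi(z)$ by $\psi(-1-z)$, which is holomorphic for $\Re z<-\frac12$, gives the same rational function $\Omega$. Using one expression or the other, we obtain
\[
\ord_m\Omega\ge\sum_{k=1}^d\min_{0\le i\le d}\ord_{m+i}b_k\qquad(m\in\Z,\ |m|\ge3).
\]
The function $a_s$ has order at least $s-1$ at the $2n$ integers in $[-n,n)$. It has order at least $-1$ at the other $48n$ integers in $[-25n,25n)$, and it has no other poles. Summing the orders of $\Omega$ over $\C$ gives
\[
\deg\Omega\ge-76n-O(1)\quad(d=2),\qquad \deg\Omega\ge-40n-O(1)\quad(d=1),
\]
with absolute implied constants. The behaviour at $+\infty$ gives
\[
\deg\Omega\le-2N-4dn=-(68+4d)n-2C .
\]
For a large enough absolute constant $C$ this is a contradiction.

The map $f\mapsto(L_s(ft^kR_s))_{s,k}$, from rational polynomials of degree less than $N$ to $\Q^{34n}$, is therefore onto. Its kernel $U$ has dimension $C$. Evaluation at $1,\dots,N$ is injective on $U$, and hence so is evaluation at some $C$ of these points. Let $q$ be the monic polynomial with those roots. The multiples of $q$ form a complement to $U$, which means that $\Delta_n\ne0$.
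\end{proof}

We fix such a $q$ for each $n$.

\section{The denominator of $\Delta_n$}\label{sec:den}
We bound $v_p(\Delta_n)$ from below in three ranges of primes.

\subsection{Small primes}

\begin{lem}\label{small}
For every prime $p$ we have $v_p(\Delta_n)\ge\dfrac{440n^2}{p-1}-O(n\log n)$.
\end{lem}

\begin{proof}
Use the polynomials $D_i=(2i)!\binom{x+i}{2i}$ as bases for the rows and for both blocks. An entry is then $L_s(F)$, where
\[
F^*=\frac{(2i)!\,(2k)!\,(2n)!^s}{(50n-1)!}\;A(x)\sum_{m=-25n}^{25n-1}\frac{e_m}{x-m}.
\]
Here $A$ is an integer-valued polynomial of degree $O(n)$, and the $e_m$ are signed binomial coefficients.

Remove the factorial prefactor. The residues are then integers, and the polynomial part is $\sum_me_m(A(x)-A(m))/(x-m)$. Its values at $\deg A+1$ consecutive integers starting from $25n$ have valuation at least $-O(\log n)$. The same therefore holds for its coefficients in the basis $\binom xm$. The identity
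\[
\sum_{m\ge0}\B\Bigl(\frac{\mathrm d^{s-2}}{\mathrm dx^{s-2}}\binom xm\Bigr)z^m=\frac{\log^{s-1}(1+z)}z\qquad(s=3,5,7),
\]
together with \eqref{nodes}, shows that every term of \eqref{value} has valuation at least $-O(\log n)$.

Restoring the prefactor, the entry has valuation at least
\[
\frac{2i+2k+2sn-50n}{p-1}-O(\log n).
\]
The lemma follows, since $34^2+18^2+16^2-40\cdot18-36\cdot16=440$.
\end{proof}

\subsection{Intermediate primes}
Let $p>n^{2/3}$. For large $n$, we have $p^2>50n$, and the numbers $\beta_s$, $\xi_s$ and $1/6!$ are $p$-integral. For $a\in\Z$ define
\begin{gather*}
\ell_a=\#\{m\in[-25n,25n):m\equiv a\bmod p\},\qquad
z_a=\#\{m\in[-n,n):m\equiv a\bmod p\},\\
c_{s,a}=\ell_a+s(1-z_a).
\end{gather*}
These are invariant under $a\mapsto-1-a$. Put $\mathcal A=\{0,1,\dots,(p-1)/2\}$.

\begin{lem}\label{middle}
For $n^{2/3}<p\le50n/7$ we have
\[
v_p(\Delta_n)\ge\frac{440n^2}p-202n-\frac{13p}6-O\Bigl(\frac{n^2}{p^2}\Bigr).
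\]
\end{lem}

\begin{proof}
We first show that if $f=\prod_{a\in\mathcal A}(t-t_a)^{i_a}$ has degree at most $52n$, then
\begin{equation}\label{entry}
v_p\bigl(L_s(qfR_s)\bigr)\ge\min_{a\in\mathcal A}\,(i_a+1-c_{s,a}).
\end{equation}
Let $F=qfR_s$ and $e=\min_a(i_a+sz_a-\ell_a)$. The right side of \eqref{entry} is $e+1-s$. Also $e=O(n/p)$, so $e<p-1$.

Counting linear factors shows that $F^*(b+px)$ has Gauss valuation at least $e$ for every $b\in\Z$. Since distinct poles of $F^*$ are incongruent modulo $p^2$, the same count gives $v_p(\rho_j)\ge e+1$. As $v_p(f_s(j))\ge-s$, the sum over $j$ in \eqref{value} satisfies the required bound.

Subtracting the polar parts, we see that the polynomial part $P\in\Z[x]$ satisfies $P(b+px)\in p^e\Z_p[x]$. Let $Q=P^{(s'-2)}$ with $s'\in\{3,s\}$. The coefficient of $x^m$ in $Q(b+px)$ has valuation at least $\max(m,e-s'+2)$. By the von Staudt--Clausen theorem, $v_p(B_m)\ge0$ for $m<p-1$, and $v_p(B_m)\ge-1$ for all $m$. Raabe's formula
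\[
\B(Q)=\frac1p\sum_{b=0}^{p-1}\B\bigl(Q(b+px)\bigr)
\]
now gives $v_p(\B(Q))\ge e+1-s'$. This proves \eqref{entry}.

Next we choose bases. Given real numbers $(\alpha_a)_{a\in\mathcal A}$, list the numbers $i+\frac12-\alpha_a$, for $a\in\mathcal A$ and integers $i\ge0$, as $\omega_0\le\omega_1\le\cdots$. Let $a_k$ be the index $a$ belonging to $\omega_k$, and take $\prod_{j<k}(t-t_{a_j})$ as the basis polynomial of degree $k$. Its exponents $i_a$ satisfy $\min_a(i_a+\frac12-\alpha_a)=\omega_k$. Every initial sum of the $\omega_k$ is at least $-\frac12\sum_a\alpha_a^2$, because
\[
\sum_{0\le i<\eta}(i+\tfrac12-\alpha)=\tfrac12\eta^2-\eta\alpha\ge-\tfrac12\alpha^2 .
\]

Put
\[
\lambda_s=s-\frac{64n}p,\qquad X_a=c_{5,a}-\lambda_5,\qquad Y_a=c_{7,a}-\lambda_7,\qquad \alpha_a=\frac{X_a+Y_a}3 .
\]
Use the bases attached to $(\alpha_a)$ for the rows, to $(X_a-\alpha_a)$ for the first block, and to $(Y_a-\alpha_a)$ for the second. By \eqref{entry}, the valuation of an entry is at least the number $\omega$ of its row, plus that of its column, minus $\lambda_s$. Hence
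\begin{equation}\label{quad}
-v_p(\Delta_n)\le18n\lambda_5+16n\lambda_7+\frac13\sum_{a\in\mathcal A}(X_a^2-X_aY_a+Y_a^2).
\end{equation}

The sum over $\mathcal A$ is half the sum over all $a$ modulo $p$, up to $O(n^2/p^2)$. Over all $a$ modulo $p$, the means of $X_a$ and $Y_a$ are $104n/p$ and $100n/p$. Each of $\ell_a$ and $z_a$ takes at most two consecutive values, so each has variance at most $\frac14$. The mean of $X_a^2-X_aY_a+Y_a^2$ is thus
\[
\frac{10416n^2}{p^2}+\operatorname{Var}(\ell)-12\operatorname{Cov}(\ell,z)+39\operatorname{Var}(z)\le\frac{10416n^2}{p^2}+13 .
\]
Finally $18n\lambda_5+16n\lambda_7=202n-2176n^2/p$ and $10416/6=1736$. Substituting in \eqref{quad} proves the lemma.
\end{proof}

\subsection{Large primes}

\begin{lem}\label{large}
We have $\displaystyle\sum_{p>50n/7}v_p(\Delta_n)\log p\ge-(1537.06+o(1))\,n^2$.
\end{lem}

\begin{proof}
Let $p>50n/7$, so that $\ell_a\le7$. We use \eqref{value} to write $M$ as a sum of matrices, and we bound the minors of each summand.

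\emph{The polynomial parts.} These have integer coefficients, so they contribute entries of valuation at least $-1$. The contribution is $p$-integral if $\deg P<2p-1$. Indeed, the only nonintegral Bernoulli number that can then occur is $B_{p-1}$, and differentiation multiplies it by $p$. In row $i$ of \eqref{matrix} we have $\deg F<i-2n+C$. Hence at most $(32n+C-p)_+$ rows are not $p$-integral.

\emph{The ordinary classes of poles.} For $0\le a<(p-1)/2$, let $J_a$ be the set of terms less than $25n$ in the sequence
\begin{equation}\label{class}
a,\quad p-1-a,\quad p+a,\quad 2p-1-a,\quad 2p+a,\quad\dots
\end{equation}
Then $\#J_a=\ell_a$. We have $z_a=1$ if $a<n$, and $z_a=0$ otherwise. Since $t_j-t_{j'}=(j-j')(j+j'+1)$, this difference has valuation exactly $1$ for distinct $j,j'\in J_a$. It is a unit for $j\in J_a$ and $j'\in[0,25n)\setminus J_a$.

Pairing $k$ with $p-k$ gives
\[
f_s(a)-f_s(p-1-a)=\sum_{k=a+1}^{p-1-a}g_s(k)\equiv0\pmod p .
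\]
As $t_{p-1-a}-t_a=p(p-1-2a)$, there is a polynomial $u_s\in\Z_p[t]$ of degree at most $1$ with $u_s(t_j)=f_s(j)$ for $j=a$ and $j=p-1-a$. The sum $\sum_{j\in J_a}\rho_ju_s(t_j)$ is a divided difference of an element of $\Z_p[[t-t_a]]$ at points of $t_a+p\Z_p$, so it is $p$-integral. What remains of the contribution of $J_a$ is the matrix $M_a$ with entries
\[
\sum_{j\in J_a,\ j\ge p}\rho_j\bigl(f_s(j)-u_s(t_j)\bigr).
\]
Each $j$ gives a matrix of rank at most one, so $M_a$ has rank at most $(\ell_a-2)_+$.

In the bases $(t-t_a)^i$ and $(t-t_a)^k$, the entries of $M_a$ have valuation at least
\[
i+k+sz_a-(\ell_a-1)-s=(i+\tfrac12)+(k+\tfrac12)-c_{s,a}.
\]
These changes of basis are unimodular and preserve the blocks. So a minor of $M_a$ with $\eta$ columns in the first block and $\eta'$ in the second has valuation at least $-\varphi_{\ell_a,z_a}(\eta,\eta')$, where
\[
\varphi_{\ell,z}(\eta,\eta')=(\ell+5-5z)\eta+(\ell+7-7z)\eta'-\eta^2-\eta\eta'-\eta'^2 .
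\]

\emph{The exceptional class.} The poles with $j\equiv(p-1)/2$ contribute a matrix of rank $O(1)$ whose entries have valuation at least $-O(1)$. There are no such poles if $p>50n$. In that case all the contributions above are $p$-integral, and $v_p(\Delta_n)\ge0$.

\emph{Expansion of the determinant.} For $\theta\in\{0,1\}$, let $\Phi_\theta(\ell,z)$ be the maximum of $\varphi_{\ell,z}(\eta,\eta')-\theta(\eta+\eta')$ over integers $\eta,\eta'\ge0$ with $\eta+\eta'\le(\ell-2)_+$. Direct inspection gives
\[
\begin{array}{c|cccccc}
\ell&\le2&3&4&5&6&7\\\hline
\Phi_0(\ell,0)&0&9&18&27&37&47\\
\Phi_0(\ell,1)&0&2&5&8&12&16\\
\Phi_1(\ell,0)&0&8&16&24&33&42\\
\Phi_1(\ell,1)&0&1&3&5&8&12
\end{array}
\]
Add all the $p$-integral contributions to the matrix of polynomial parts. A minor of size $k$ of the resulting matrix has valuation at least $-\min(k,(32n+C-p)_+)$. The determinant of a sum of matrices is a signed sum of products of minors, one from each summand, with sizes adding up to $34n$. We obtain the two bounds
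\begin{align}
-v_p(\Delta_n)&\le(32n-p)_++\sum_a\Phi_0(\ell_a,z_a)+O(1),\label{b0}\\
-v_p(\Delta_n)&\le34n+\sum_a\Phi_1(\ell_a,z_a)+O(1).\label{b1}
\end{align}

\emph{Summation over $p$.} Write $p=un$ and $a=\alpha n$. We use \eqref{b0} for $u>25/2$, where $\ell_a\le4$, and \eqref{b1} for $u\le25/2$. By the prime number theorem, the sum over $p$ with weight $\log p$ becomes an integral over $u$. In the respective ranges,
\[
\Phi_0(\ell,0)=9(\ell-2)_+,\qquad \Phi_1(\ell,0)=8(\ell-2)_++(\ell-5)_+ .
\]
Since $\ell_a$ takes at most two consecutive values, $\sum_a(\ell_a-k)_+=n(25-ku/2)_++O(1)$ for $k=2,5$.

It remains to subtract the savings from the classes with $z_a=1$, that is, with $\alpha<1$. By \eqref{class}, the conditions $\ell_a\ge3,4,5,6,7$ become respectively
\[
u<25-\alpha,\quad u<\frac{25+\alpha}2,\quad u<\frac{25-\alpha}2,\quad u<\frac{25+\alpha}3,\quad u<\frac{25-\alpha}3 .
\]
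In the strip $0<\alpha<1$, $u>25/2$, the first two regions have areas $12$ and $\frac14$. The corresponding increments of $\Phi_0(\ell,0)-\Phi_0(\ell,1)$ are $7$ and $6$. This range therefore contributes
\[
\int_{25/2}^{32}\bigl(9(25-u)_++32-u\bigr)\dd u-7\cdot12-\frac64=807.75 .
\]
In the rectangle $0<\alpha<1$, $50/7<u<25/2$, the five regions have areas $\frac{75}{14},\frac{75}{14},\frac{143}{28},\frac{19}{14},\frac{43}{42}$. The increments of $\Phi_1(\ell,0)-\Phi_1(\ell,1)$ are $7,6,6,6,5$, for a total saving of $\frac{4769}{42}$. This range contributes
\[
\int_{50/7}^{25/2}\bigl(8(25-u)+(25-\tfrac52u)_++34\bigr)\dd u-\frac{4769}{42}=\frac{5900}7-\frac{4769}{42}<729.31 .
\]
Adding the two contributions proves the lemma.
\end{proof}

\section{Upper bound for $\Delta_n$}\label{sec:ub}

\begin{prop}\label{upper}
We have $\log|\Delta_n|\le440n^2\log n-2441n^2$ for all large $n$.
\end{prop}

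We begin with an energy estimate. For $y\ge0$ put
\[
W_k(y)=\int_0^k\log(y^2+v^2)\dd v,\qquad V_r(y)=(r-3)\pi y+W_{25}(y)-rW_1(y).
\]
Thus $V_r(0)=50(\log25-1)+2r$ and $V_7=\frac12(V_5+V_9)$. For distinct points $y_l\ge0$ with weights $\epsilon_l\ge0$, set
\[
\mathcal E_r(\epsilon)=\sum_{l\ne l'}\epsilon_l\epsilon_{l'}\log|y_l^2-y_{l'}^2|-\sum_l\epsilon_lV_r(y_l).
\]

\begin{lem}\label{energy}
Let $(r,H)$ be $(5,26)$ or $(9,24)$. Suppose that $\sum_l\epsilon_l=H$ and that $\epsilon_l\le2/n$ for all $l$. Then, uniformly in the points and weights,
\[
\mathcal E_r(\epsilon)\le E_r+o(1)-\sum_l\epsilon_l(y_l-y_*)_+\qquad(n\to\infty),
\]
where $y_*$, $E_5$ and $E_9$ are absolute constants with $E_5<-1552.6$ and $E_9<-2666.4$.
\end{lem}

\begin{proof}
For $c\ge0$ write $S=\sqrt{c^2+625}$ and $T=\sqrt{c^2+1}$, and put
\[
m(c)=\tfrac12\,(rT-S-2c+25-r).
\]
Then $m(0)=0$, and
\begin{equation}\label{abel}
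V_r(y)-V_r(0)=4\int_0^y\arcosh(y/c)\,m'(c)\dd c .
\end{equation}
To check this, differentiate in $y$ and use $W_k'(y)=\pi-2\arctan(y/k)$ together with
\[
\int_0^y\frac{\mathrm dc}{\sqrt{y^2-c^2}}=\frac\pi2,\qquad
\int_0^y\frac{c\dd c}{\sqrt{(y^2-c^2)(c^2+k^2)}}=\arctan\frac yk .
\]
Take $b=22$ if $r=5$, and $b=9$ if $r=9$. In both cases $m(b)>26\ge H$, and $m'>0$ on $[b,\infty)$.

Let $\mu_c$ be the arcsine probability measure on $[0,c^2]$. Its potential is
\[
\int\log|y^2-w|\dd\mu_c(w)=2\log(c/2)+2\arcosh\max(1,y/c).
\]
Define a signed measure of total mass $H$ by
\[
\sigma=\int_0^b\mu_c\,m'(c)\dd c-(m(b)-H)\mu_b .
\]
Write $U(z)=\int\log|z-w|\dd\sigma(w)$, and write $I(\nu)=\iint\log|z-w|\dd\nu(z)\dd\nu(w)$ for a measure $\nu$. By \eqref{abel} and the two properties of $b$,
\[
2U(y^2)-V_r(y)\le K:=4H\log\frac b2-4\int_0^b\frac{m(c)}c\dd c-V_r(0)\qquad(y\ge0).
\]
Since $V_r(y)\sim(r-3)\pi y$ and $U(y^2)=O(\log y)$ at infinity, we may replace $K$ here by $K-(y-y_*)_+$ for a suitable $y_*$. The mutual energy of $\mu_c$ and $\mu_{c'}$ is $2\log(\max(c,c')/2)$, and so
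\[
I(\sigma)=2H^2\log\frac b2-2\int_0^b\frac{m(c)^2}c\dd c .
\]

Let $\nu$ be obtained by spreading the mass $\epsilon_l$ uniformly over the circle of radius $1/n$ about $y_l^2$. A compactly supported signed measure of mass zero, whose positive and negative parts have finite energy, has $I\le0$ \cite[Lemma I.1.8]{ST}. Applied to $\nu-\sigma$, this gives
\[
I(\nu)\le2\int U\dd\nu-I(\sigma).
\]
The mutual energy of the uniform probability measures on two circles is at least the logarithm of the distance between their centres. The diagonal terms of $I(\nu)$ add up to $O(n^{-1}\log n)$. Moreover, $U$ is continuous on $\C$ and equals $H\log|z|+o(1)$ at infinity, so it is uniformly continuous. The inequality of the lemma follows, with
\[
E_r=HK-I(\sigma)=2H^2\log\frac b2-HV_r(0)+2\int_0^b\frac{m(m-2H)}c\dd c .
\]

The last integral is elementary. Put
\begin{align*}
\Psi_1(c)&=(2c+64)S+1250\log(c+S)-1600\log(25+S),\\
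\Psi_2(c)&=(S+2c+64)T+626\log(S+T)-50\log(S+25T)\\
&\qquad+2\log(c+T)-64\log(1+T).
\end{align*}
Then $c\Psi_1'=4(c+16)S-1600$ and $c\Psi_2'=2ST+4(c+16)T-114$. In both cases $2H=57-r$ and $2(m-H)=rT-S-2c-32$. Squaring gives
\[
2\int_0^b\frac{m(m-2H)}c\dd c=\frac{(r^2+5)b^2}4+64b+\frac12\Bigl[\Psi_1-r\Psi_2\Bigr]_0^b .
\]
The values needed are, to within $0.001$,
\[
\begin{array}{c|rrr}
c&0&9&22\\\hline
\Psi_1(c)&-635.642&334.471&2107.573\\
\Psi_2(c)&1888.606&2801.303&5112.468
\end{array}
\]
Rounding each of the three terms of $E_r$ upwards, we find
\begin{align*}
E_5&<3241.96-3144.53-1650.04<-1552.6,\\
E_9&<1732.70-3094.65-1304.56<-2666.4.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
By \eqref{kernel}, the coefficient of $ye^{-2\pi y}$ in the kernel of $L_5$ is $\frac43\pi^4+4\beta_5\pi^2$. It is nonzero because $\pi^2$ is irrational. So for some real $\tau$ the kernel of $L_7-\tau L_5$ is $O(ye^{-4\pi y})$.

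For $k<16n$ we have $t^kR_7=(t^kD_n^2)R_5$, and $\deg(t^kD_n^2)<18n$. The column $(L_5(q\,t^{i+k}R_7))_i$ is therefore a combination of columns of the first block. Hence we may replace $L_7$ by $L_7-\tau L_5$ in \eqref{matrix} without changing $\Delta_n$.

Write each column as an integral in its own variable $y_l$, scaled so that $t=-\frac14-n^2y_l^2$. By multilinearity, the rows produce the Vandermonde determinant of all $34n$ values of $t$. Antisymmetrizing within each block produces the Vandermonde determinant of that block. Comparing sums with integrals gives, uniformly for $y\ge0$,
\[
\log\bigl|D_{kn}(-\tfrac14-n^2y^2)\bigr|=2kn\log n+nW_k(y)+O(\log n)\qquad(k=1,25).
\]
Also $|q(t)|\le n^{O(1)}(1+y)^{2C}$. The powers of $n$ add up exactly as in Lemma \ref{small}, and we obtain
\[
|\Delta_n|\le n^{440n^2+O(n)}\int_{[0,\infty)^{34n}}G\,\prod_l(1+y_l)^{2C+1}\dd y_l,
\]
where
\[
G=\prod_{l<l'}|y_l^2-y_{l'}^2|^{e(l,l')}\prod_{l\le18n}e^{-nV_5(y_l)}\prod_{l>18n}e^{-nV_7(y_l)} .
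\]
Here $e(l,l')=2$ if $l$ and $l'$ belong to the same block, and $e(l,l')=1$ otherwise.

Take weights $(\epsilon_l,\epsilon'_l)=(\frac1n,0)$ for $l\le18n$, and $(\epsilon_l,\epsilon'_l)=(\frac1{2n},\frac3{2n})$ for $l>18n$. Then $\sum\epsilon_l=26$ and $\sum\epsilon_l'=24$. Comparing coefficients gives the identity
\[
n^{-2}\log G=\mathcal E_5(\epsilon)+\tfrac13\,\mathcal E_9(\epsilon').
\]
Now apply Lemma \ref{energy}. The terms $(y_l-y_*)_+$ make the integral over each variable $O(1)$, so
\[
\log|\Delta_n|\le440n^2\log n+\bigl(E_5+\tfrac13E_9+o(1)\bigr)n^2 .
\]
Finally, $E_5+\frac13E_9<-2441.4$.
\end{proof}

\section{Proof of Theorem \ref{thm}}
Suppose that the dimension is at most $2$. Since $\zeta(3)$ is irrational, \eqref{hyp} holds. By Proposition \ref{nv}, $\Delta_n$ is a nonzero rational number for all large $n$, and hence
\[
\log|\Delta_n|=\sum_pv_p(\Delta_n)\log p .
\]
Use Lemma \ref{small} for $p\le n^{2/3}$, Lemma \ref{middle} for $n^{2/3}<p\le50n/7$, and Lemma \ref{large} for the remaining primes. The error terms in the first two lemmas contribute $o(n^2)$. So does replacing $1/p$ by $1/(p-1)$ in the second. The prime number theorem gives
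\[
\sum_{p\le X}\frac{\log p}{p-1}=\log X-\gamma+o(1),\qquad
\sum_{p\le X}\log p\sim X,\qquad \sum_{p\le X}p\log p\sim\frac{X^2}2,
\]
where $\gamma$ is Euler's constant. Therefore
\begin{align*}
\liminf_{n\to\infty}\frac{\log|\Delta_n|-440n^2\log n}{n^2}
&\ge440\Bigl(\log\frac{50}7-\gamma\Bigr)-202\cdot\frac{50}7-\frac{13}{12}\Bigl(\frac{50}7\Bigr)^2-1537.06\\
&>611.11-1442.86-55.28-1537.06\\
&=-2424.09 .
\end{align*}
By Proposition \ref{upper}, the same quantity is at most $-2441$. This contradiction proves the theorem.\qed

\section{Remarks}

(1) The condition $h_5+5=h_7+7$ makes the two blocks reach the same degree at infinity. The inequality $h_7+7\le h_5+5$ is what permits the column operation in \S\ref{sec:ub}. The factors $D_n^5$ and $D_n^7$ make $c_{5,a}$ and $c_{7,a}$ equal when $z_a=1$, and they account for the savings in Lemma \ref{large}. The numbers $25$, $18$ and $16$ are convenient, and we do not claim that they are optimal.

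\medskip
(2) Both relations in \eqref{hyp} are used. A single relation among $1,\zeta(3),\zeta(5)$ supplies only the first block, and the kernel of size $e^{-4\pi y}$ is then unavailable. Compared with the irrationality of $\zeta(5)$, there is also an extra cost: the Bernoulli denominators of $\Lambda_3$ first occur in degree $2p-1$, whereas those of $\Lambda_5$ first occur in degree $4p-1$. We have not found parameters for which the one-block estimates give a contradiction.

\end{document}
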